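# Hausdorff dimension of the critical energies of one-frequency operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-frequency Schrödinger and Jacobi operators with arbitrary analytic coefficients. We prove that, for every irrational frequency, the set of critical energies has Hausdorff dimension at most $1/2$. If the frequency is exponentially well approximated by rationals, the dimension is zero.

## 1. Introduction

An electron on a planar lattice in a uniform magnetic field is modelled by a one-frequency Jacobi matrix on $\ell^2(\mathbb Z)$,

$$
(H_\theta u)_n=c(\theta+n\alpha)u_{n+1}+\overline{c(\theta+(n-1)\alpha)}\,u_{n-1}+v(\theta+n\alpha)u_n. \tag{1.1}
$$

Here $\theta\in\mathbb T=\mathbb R/\mathbb Z$, the flux $\alpha$ is irrational, and $v$ is real. The choice $c\equiv1$ gives Schrödinger operators. These operators exhibit a metal–insulator transition, and the energies at which it occurs are the least understood part of the spectrum. Our aim is to bound the size of the set of these energies, for all analytic coefficients and all irrational $\alpha$.

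Let $c$ and $v$ be analytic, and let $c$ have no zeros. Avila's global theory [A1] divides the spectrum $\Sigma$ according to the Lyapunov exponent $L$ and the acceleration $\omega$, both recalled in Section 2.1. An energy is *supercritical* if $L>0$, *subcritical* if $L=\omega=0$, and *critical* if it lies in

$$
\mathcal C=\{E\in\mathbb R:\ L(E)=0,\ \omega(E)>0\}.
$$

For Harper's operator, $c\equiv1$ and $v=2\cos2\pi\theta$, the whole spectrum is critical. The bandwidth computations of Thouless [T] led to the conjecture that this spectrum has dimension at most $1/2$, which was proved by Becker, Jitomirskaya and Krasovsky [BJK1]. We show that the bound follows from criticality alone. Write $\mathcal H^s$ for Hausdorff measure, and let $\beta(\alpha)=\limsup_{q\to\infty}-q^{-1}\log\operatorname{dist}(q\alpha,\mathbb Z)$.

**Theorem 1.** *Let $\alpha$ be irrational, let $c,v$ be analytic, and let $c$ have no zeros on $\mathbb T$. Then*

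1. *$\dim_H\mathcal C\le1/2$, and in fact $\mathcal C$ has $\sigma$-finite $\mathcal H^{1/2}$ measure;*
2. *$\mathcal H^{1/2}(\mathcal C)<\infty$ if $\omega$ is constant on $\mathcal C$;*
3. *$\dim_H\mathcal C=0$ if $\beta(\alpha)>0$.*

The theorem comes from an estimate on the set where the Lyapunov exponent is small.

**Theorem 2.** *Under the same assumptions, all but countably many points of $\mathcal C$ lie in an open interval $I$ for which there is a constant $C$ with*

$$
|\{E\in I:\ L(E)\le\varepsilon\}|\le C\varepsilon\qquad\text{for all }\varepsilon>0.
$$

Two facts about the size of $\mathcal C$ were available for general potentials. It is empty for a typical potential [A1], and it always has Lebesgue measure zero, by Kotani theory, renormalization and reducibility to rotations [AK, AFK]. To our knowledge, no bound on its dimension below $1$ was known.

Dimension bounds have been confined to explicit models. For Harper's operator, Last [La] obtained the bound $1/2$ for a generic set of frequencies of measure zero. Dimension zero was proved for some Liouville frequencies in [LS], and whenever $\beta(\alpha)>0$ in [ALSZ]. The dimension can be positive [HLQZ]; see also [QW]. We make no claim that $1/2$ is optimal.

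Becker, Han and Jitomirskaya [BHJ] treated graphene. They observed that a *singularity*, meaning a zero of $c$, forces a thin spectrum: a change in a weak bond is small in trace norm, and so moves the eigenvalues little in total. In [BJK1] a hidden singularity of Harper's operator is exposed by the chiral gauge, and the bound $1/2$ is proved for every irrational frequency, also for graphene. The extended Harper model followed in [BJK2], with the bound $1/3$ in the presence of a double zero.

The proofs in [BJK1, BJK2] need an explicit transform to singular form and an explicit commutator identity for finite blocks. Neither is available for a general analytic potential. Our argument does without them. For matrices that are already singular it also does without analyticity.

**Theorem 3.** *Let $\alpha$ be irrational and let $c,v$ be continuous. Suppose that $\log|c|\in L^1(\mathbb T)$ and $|c(\theta)|\le C|\theta-\theta_0|^k$ for some $\theta_0$ and $k>0$. Then*

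1. *$|\{E\in\mathbb R: L(E)\le\varepsilon\}|\le C'\varepsilon^k$ for $0<\varepsilon\le1$;*
2. *$\mathcal H^{1/(1+k)}(\{E\in\mathbb R:L(E)=0\})<\infty$.*

This makes quantitative the argument of [BHJ, Section 6.1], where Dombrowski's theorem [D] and Kotani theory are combined to show that $\{L=0\}$ is a null set.

Together with known results on non-critical energies, Theorem 1 rules out dimensions strictly between $1/2$ and $1$.

**Theorem 4.** *Let $c\equiv1$ and let $v$ be analytic. For almost every $\alpha$,*

1. *every open interval $I$ satisfies $|\Sigma\cap I|>0$ or $\dim_H(\Sigma\cap I)\le1/2$;*
2. *for almost every $\theta$, the singular parts of the spectral measures of $H_\theta$ are carried by a set of Hausdorff dimension at most $1/2$.*

We use the idea of [BHJ] as follows. A simple zero of $c$ produces bonds of size $O(\delta)$ with density $\delta$. Multiplying these bonds by a large constant costs $O(\delta^2)$ in trace norm per site. By Herman's subharmonicity argument [H], it raises the logarithmic determinant per site by a multiple of $\delta$ at every energy with $L\le\delta$. So small a perturbation can do this only on a set of energies of measure $O(\delta)$.

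This reasoning needs only an inequality between determinants. Our main task is to derive that inequality from criticality when $c$ has no zeros. We build a gauge transformation from the unstable direction of the complexified cocycle. A Wiener–Hopf factorization then exposes the singularity, with no small denominators. The gauge depends on the energy, so monotonicity in the energy has to be restored. We do this by bounding the current that a critical state can carry.

Section 2 collects background, and Section 3 states three main lemmas. They are proved in Sections 4, 5 and 6. Section 7 derives the theorems. The appendix proves the bound on currents.

## 2. Preliminaries

We write $e(x)=e^{2\pi ix}$, and $|X|$ for the Lebesgue measure of $X\subset\mathbb R$. A diagonal unitary replaces $c$ by $a=|c|$ in (1.1), and we work with $a$ from now on. If $c$ is analytic without zeros, so is $a$.

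### 2.1. Transfer matrices and acceleration

The equation $H_\theta u=zu$ propagates the vectors $(u_n,\,a(\theta+(n-1)\alpha)u_{n-1})$ by the matrices $A_z(\theta+n\alpha)$, where

$$
A_z(\theta)=\frac1{a(\theta)}\begin{pmatrix}z-v(\theta)&-1\\ a(\theta)^2&0\end{pmatrix}\in SL(2,\mathbb C).
$$

Let $L(z)\ge0$ be the Lyapunov exponent of this cocycle, and let $N$ be the density of states measure. If $\log a\in L^1$, the Thouless formula holds:

$$
L(z)=\int\log|z-x|\,dN(x)-\int_{\mathbb T}\log a,\qquad z\in\mathbb C. \tag{2.1}
$$

In the setting of Theorem 1, fix a strip around $\mathbb T$ in which $a,v$ are holomorphic and $a\neq0$. Let $L(z,t)$ be the Lyapunov exponent of $A_z(\cdot+it)$. We use the following facts from [A1]; for continuity see also [AJS].

- **(G1)** $L(z,t)$ is continuous. It is convex in $t$, with right derivative in $2\pi\mathbb Z$. The acceleration is $\omega(E)=\frac1{2\pi}\partial_t^+L(E,0)$.
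- **(G2)** If $L(z,\cdot)$ is positive and affine near $t$, then $A_z(\cdot+it)$ is uniformly hyperbolic.
- **(G3)** Uniform hyperbolicity is an open condition. Where it holds, the unstable direction is holomorphic in $(\theta,z)$.

If the unstable direction is spanned by $(1,r(\theta))$, its invariance reads

$$
r(\theta+\alpha)=\frac{a(\theta)^2}{z-v(\theta)-r(\theta)}. \tag{2.2}
$$

Suppose that $r$ is finite and nonzero on $\operatorname{Im}\theta=t$, and put $\mu(\theta)=a(\theta)/r(\theta+\alpha)$. Then $A_z(\theta)$ maps $(1,r(\theta))$ to $\mu(\theta)(1,r(\theta+\alpha))$. Hence

$$
a(\theta)\mu(\theta)+\frac{a(\theta-\alpha)}{\mu(\theta-\alpha)}=z-v(\theta),\qquad L(z,t)=\int_{\mathbb T}\log|\mu(\theta+it)|\,d\theta. \tag{2.3}
$$

### 2.2. The determinant per site

On $L^2(\mathbb T;\ell^2(\mathbb Z))$ let $(Uu)_n=u_{n+1}$, and let $f\in L^\infty(\mathbb T)$ act as multiplication by $f(\theta+n\alpha)$. Thus $UfU^{-1}=f(\cdot+\alpha)$. These operators generate a von Neumann algebra $\mathcal M$ with the faithful normal tracial state

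$$
\tau(x)=\int_{\mathbb T}\langle x_\theta\delta_0,\delta_0\rangle\,d\theta .
$$

The family (1.1) becomes the element $H=aU+U^{-1}a+v$. The spectral distribution of $U$ under $\tau$ is uniform on the unit circle.

Two kinds of $*$-automorphisms preserve $\tau$. *Translations* fix $U$ and send $f$ to $f(\cdot+s)$. *Gauge transformations* fix every $f$ and send $U$ to $dU$, where $d$ is a function of modulus one.

Let $\operatorname{ld}x=\tau(\log|x|)\in[-\infty,\infty)$ be the logarithm of the Fuglede–Kadison determinant. It is invariant under these automorphisms and has the following standard properties [FK, B, HS].

- **(D1)** $\operatorname{ld}(xy)=\operatorname{ld}x+\operatorname{ld}y$ and $\operatorname{ld}(1+xy)=\operatorname{ld}(1+yx)$.
- **(D2)** Along a $C^1$ path of invertible elements, $\frac d{ds}\operatorname{ld}x=\operatorname{Re}\tau(x^{-1}\dot x)$.
- **(D3)** If $x(z)$ is holomorphic on a domain, then $\operatorname{ld}x(z)$ is subharmonic or identically $-\infty$. It is harmonic where $x(z)$ is invertible.

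If $P$ is a projection and $y=yP$, then (D1) gives

$$
\operatorname{ld}(1+y)=\operatorname{ld}(1+PyP)\le\tau(P)\log(1+\|y\|). \tag{2.4}
$$

In this notation, (2.1) says that $\operatorname{ld}(z-H)=L(z)+\int\log a$.

### 2.3. Complex phases

For a series $x=\sum x_{jl}\,e(j\theta)U^l$ we call $j$ the *mode* of a term. The value of $x$ at *height* $t$ is

$$
x^t=\sum_{j,l} x_{jl}\,e^{-2\pi jt}e(j\theta)U^l\in\mathcal M,
$$

whenever this sum converges absolutely.

**Lemma 2.1.** *Let $x^t,y^t$ be defined for $t$ in an open interval, and let $w$ be a bounded Borel function of $U$. Put $f(t)=\operatorname{ld}(x^t+y^tw)$.*

1. *The function $f$ is finite and convex, or identically $-\infty$.*
2. *Suppose that $x,y$ have no negative modes, and let $x_0,y_0$ be their parts of mode zero. Then $f$ is nonincreasing and $f\ge\operatorname{ld}(x_0+y_0w)$.*

*Proof.* Replace $e^{-2\pi jt}$ by $\zeta^j$, where $\zeta=e(s+it)$. By (D3) we obtain a subharmonic function of $\zeta$ on an annulus. It is radial, because translations fix $w$. This gives (1). In case (2) the function is subharmonic on a whole disc. It is therefore nondecreasing in $|\zeta|$ and bounded below by its value at $0$. ∎

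## 3. Main lemmas

The next definition isolates what we need from a zero of the hopping coefficient.

**Definition 3.1.** We say that $H$ has a *singularity of order $k>0$ at $E_0\in\mathbb R$* if there are a disc $\Omega$ centred at $E_0$, holomorphic maps $T,B:\Omega\to\mathcal M$, a continuous function $h:\Omega\to\mathbb R$ and a constant $C_0$ with the following properties.

- **(a)** For real $E\in\Omega$, the element $T(E)$ is self-adjoint and $\operatorname{ld}T(E)=h(E)+L(E)$.
- **(b)** $T'(E_0)$ is positive and invertible.
- **(c)** For every $\delta\in(0,1)$ there are a projection $p$ with $\tau(p)=\delta$ and an element $w=pwp$ with $\|w\|\le C_0\delta^k$ such that
$$
\operatorname{ld}\big(T(z)+B(z)w\big)\ge h(z)+5\delta\qquad\text{for all }z\in\Omega .
$$

It matters that $p$ and $w$ do not depend on $z$.

**Lemma 3.2.** *If $H$ has a singularity of order $k$ at $E_0$, then there are an open interval $I\ni E_0$ and a constant $C$ such that*

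$$
|\{E\in I:\ L(E)\le\varepsilon\}|\le C\varepsilon^k\qquad\text{for all }\varepsilon>0. \tag{3.1}
$$

Put $\mathcal C_m=\{E\in\mathcal C:\omega(E)=m\}$.

**Lemma 3.3.** *In the setting of Theorem 1, $H$ has a singularity of order $1$ at every non-isolated point of $\mathcal C_m$, for each $m\geq 1$.*

**Lemma 3.4.** *If (3.1) holds on an open interval $I$, then $\{E\in I:L(E)=0\}$ has finite $\mathcal H^{1/(1+k)}$ measure.*

## 4. Proof of Lemma 3.2

### 4.1. Dissipative perturbations

The following lemma takes the place of the Lidskii inequalities in [BHJ].

**Lemma 4.1.** *Let $T,\Gamma\in\mathcal M$ satisfy $\operatorname{Im}T\ge\gamma>0$ and $\Gamma\ge0$. Let $P$ be the support projection of $\Gamma$. Then*

1. *$0\le\operatorname{ld}(T+i\Gamma)-\operatorname{ld}T\le\tau(\Gamma)/\gamma$;*
2. *$\operatorname{ld}(T+\Gamma^{1/2}Q\Gamma^{1/2})\le\operatorname{ld}(T+i\Gamma)+\tau(P)\log3$ for every $Q\in\mathcal M$ with $\|Q\|\le1$.*

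*Proof.* For $s\ge0$, the inverse of $T+is\Gamma$ has norm at most $1/\gamma$ and negative imaginary part. By (D2),

$$
\frac d{ds}\operatorname{ld}(T+is\Gamma)=-\tau\big(\Gamma\operatorname{Im}(T+is\Gamma)^{-1}\big)\in[0,\tau(\Gamma)/\gamma].
$$

Integrating over $[0,1]$ gives (1).

For (2), put $M=\Gamma^{1/2}(T+i\Gamma)^{-1}\Gamma^{1/2}$. Given a vector $f$, let $u=(T+i\Gamma)^{-1}\Gamma^{1/2}f$. Then

$$
\|Mf\|^2=\langle\Gamma u,u\rangle\le|\langle(T+i\Gamma)u,u\rangle|\le\|f\|\,\|Mf\|,
$$

so $\|M\|\le1$. By (D1),

$$
\operatorname{ld}(T+\Gamma^{1/2}Q\Gamma^{1/2})=\operatorname{ld}(T+i\Gamma)+\operatorname{ld}\big(1+(Q-i)M\big).
$$

Since $M=MP$, the claim follows from (2.4). ∎

### 4.2. The measure estimate

By (b), there are $\rho,\gamma>0$ such that the closed disc $|z-E_0|\le2\rho$ lies in $\Omega$ and $\operatorname{Re}T'\ge\gamma$ on it. Since $T$ is self-adjoint on the real axis, integration in the vertical direction gives

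$$
\operatorname{Im}T(z)\ge\gamma\operatorname{Im}z\quad\text{on}\quad\Omega_+=\{|z-E_0|<\rho,\ \operatorname{Im}z>0\}.
$$

Fix $\delta\in(0,1)$, take $p,w$ from (c), and set $\sigma=C_0\delta^k$. Define

$$
\Gamma_z=\sigma\big(p+B(z)pB(z)^*\big),\qquad\Gamma=3\int_{\mathbb T}\Gamma_{E_0+2\rho e(x)}\,dx .
$$

Then $\tau(\Gamma)\le C\delta^{1+k}$. For each vector $u$, the function $z\mapsto\langle\Gamma_zu,u\rangle$ is nonnegative and subharmonic. The Poisson kernel of a disc is at most $3$ on the concentric disc of half the radius. Hence $\Gamma_z\le\Gamma$ for $z\in\Omega_+$.

The support projection of $\Gamma_z$ has trace at most $2\delta$. Both $X=\sigma^{1/2}B(z)p$ and $Y=\sigma^{1/2}p$ can be written as $\Gamma_z^{1/2}$ times a contraction in $\mathcal M$, since $XX^*+YY^*=\Gamma_z$. Therefore

$$
B(z)w=X(w/\sigma)Y^*=\Gamma_z^{1/2}Q\Gamma_z^{1/2}\quad\text{with }\|Q\|\le1 .
$$

We apply part (1) of Lemma 4.1, then part (2), and then (c). For $z\in\Omega_+$ this gives

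$$
\operatorname{ld}(T(z)+i\Gamma)\ge\operatorname{ld}(T(z)+i\Gamma_z)\ge h(z)+5\delta-2\delta\log3\ge h(z)+2\delta. \tag{4.1}
$$

Now consider $F(z)=\operatorname{ld}(T(z)+i\Gamma)-\operatorname{ld}T(z)$. By (D3) and Lemma 4.1(1), it is harmonic and nonnegative on $\Omega_+$, and

$$
F(z_0)\le C\delta^{1+k}\quad\text{at }z_0=E_0+i\rho/2 .
$$

Let $I=(E_0-\rho/2,E_0+\rho/2)$. The function $\operatorname{ld}T(z)$ is upper semicontinuous on $\Omega$. So (4.1) and (a) imply

$$
\liminf_{z\to E}F(z)\ge2\delta-L(E),\qquad E\in I .
$$

The right side is at least $\delta$ when $L(E)\le\delta$. The harmonic measure of $\Omega_+$ at $z_0$ has density bounded below on $I$. Consequently

$$
\delta\,|\{E\in I:L(E)\le\delta\}|\le CF(z_0)\le C\delta^{1+k}.
$$

This is (3.1) for $\varepsilon<1$. The case $\varepsilon\ge1$ is trivial. ∎

## 5. Proof of Lemma 3.3

Let $E_0$ be a non-isolated point of $\mathcal C_m$. Throughout, $\Omega$ is a disc centred at $E_0$, which we shrink finitely many times.

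### 5.1. The unstable multiplier

This step follows the stratification argument of [A1]. By (G1), $L(E_0,t)=2\pi mt$ for small $t\ge0$. By (G2), the cocycle is uniformly hyperbolic at all small positive heights. There $r(\cdot,E_0)$ is a holomorphic map to the Riemann sphere. By (2.2), it is neither identically $0$ nor identically $\infty$.

We can thus choose small heights $0<t_0<t_1<t_2<t_3$ such that $r(\cdot,E_0)$ is finite and nonzero on $t_0\le\operatorname{Im}\theta\le t_3$. By (G3) this persists for $z\in\Omega$, and $\mu(\theta,z)$ is holomorphic and nonzero there.

The mean of $\log|\mu(\cdot+it,E_0)|$ equals $2\pi mt$, so $\mu$ has winding number $-m$. Hence

$$
\mu=e(-m\theta)\exp g,\qquad g(\theta,z)=\sum_{j\in\mathbb Z}g_j(z)e(j\theta),
$$

with $g$ holomorphic and bounded. Put $\Lambda=g_0$. By (2.3),

$$
L(z,t)=2\pi mt+\operatorname{Re}\Lambda(z),\qquad z\in\Omega,\quad t_0\le t\le t_3. \tag{5.1}
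$$

Let $E\in\mathcal C_m\cap\Omega$. The convex function $L(E,\cdot)$ has slope $2\pi m$ both at $0+$ and on $[t_0,t_3]$, and it vanishes at $0$. It therefore equals $2\pi mt$ on $[0,t_3]$, and $\operatorname{Re}\Lambda(E)=0$. Such energies accumulate at $E_0$, so real analyticity gives

$$
\operatorname{Re}\Lambda=0\quad\text{on }\Omega\cap\mathbb R. \tag{5.2}
$$

### 5.2. An energy-dependent gauge

For $j<0$ we have $|g_j(z)|\le Ce^{-2\pi|j|t_3}$. Thus

$$
\psi(\theta,z)=\Lambda(z)+\sum_{j<0}\Big(g_j(z)e(j\theta)-\overline{g_j(\bar z)}\,e(-j\theta)\Big)
$$

is holomorphic for $|\operatorname{Im}\theta|<t_3$ and $z\in\Omega$. By (5.2), it is purely imaginary when $\theta$ and $z$ are real. The difference $g_+=g-\psi$ has only positive modes. Define

$$
d=e(-m\theta)\exp\psi,\qquad S(z)=z-v-a\,d\,U-U^{-1}d^{-1}a .
$$

For real $E$, the element $S(E)$ is the image of $E-H$ under the gauge transformation $U\mapsto d(\cdot,E)U$. So it is self-adjoint, and

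$$
\operatorname{ld}S(E)=L(E)+\int\log a. \tag{5.3}
$$

At heights between $t_0$ and $t_3$, equation (2.3) and the identity $\mu=d\exp g_+$ give

$$
S=\big(1-U^{-1}(d\mu)^{-1}\big)\,a\,(\mu-dU)=K\,(\exp g_+-U), \tag{5.4}
$$

where

$$
K=\big(1-U^{-1}(d\mu)^{-1}\big)\,a\,d .
$$

The lowest mode of the last factor in (5.4) is $1-U$. It will play the role of a hopping coefficient with a simple zero.

**Remark.** For Harper's operator one may take the strip high up, and then $d=-e(-\theta)$. This gives $S(z)=z-e(-\theta)(1-U)-(1-U^{-1})e(\theta)$, which is a form of the chiral gauge of [BJK1].

### 5.3. The singularity

Let $\mathcal B$ be the Banach algebra of series with finite norm

$$
\|x\|_{\mathcal B}=\sum_{j,l}|x_{jl}|\max\big(e^{-2\pi jt_1},e^{-2\pi jt_2}\big).
$$

For $t\in[t_1,t_2]$, the map $x\mapsto x^t$ is a contractive homomorphism into $\mathcal M$. A bounded holomorphic function on a fixed larger strip lies in $\mathcal B$, with norm at most a constant times its supremum. In particular, all terms of (5.4) are holomorphic maps from $\Omega$ to $\mathcal B$.

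**Lemma 5.1.** *After shrinking $\Omega$, the element $K(z)$ is invertible in $\mathcal B$, and*

$$
\operatorname{ld}K(z)^t=2\pi mt+\operatorname{Re}\Lambda(z)+\int\log a,\qquad t_1\le t\le t_2 .
$$

*Proof.* Put $x=U^{-1}(d\mu)^{-1}$. Then $x^n=U^{-n}f_n$, where $f_n$ is a product of $n$ consecutive translates of $(d\mu)^{-1}$. At $z=E_0$, the mean of $\log|d\mu|$ at height $t$ is $4\pi mt>0$. By unique ergodicity, $f_n$ tends to zero exponentially, uniformly on a strip slightly larger than $t_1\le\operatorname{Im}\theta\le t_2$.

So $x$ has spectral radius less than $1$ in $\mathcal B$ at $z=E_0$, and hence also for nearby $z$. This proves invertibility. Since $\tau((x^t)^n)=0$ for $n\ge1$, applying (D2) to $1-sx^t$ gives $\operatorname{ld}(1-x^t)=0$. What remains is the mean of $\log|ad|$ at height $t$, which has the stated value. ∎

The next lemma is a Wiener–Hopf factorization near the identity.

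**Lemma 5.2.** *After shrinking $\Omega$, there are holomorphic maps $Y,W:\Omega\to\mathcal B$ with $W=KY$ such that $Y-1$ has only positive modes and the modes of $W$ are bounded above, uniformly in $z$.*

*Proof.* Finite sums are dense in $\mathcal B$. So we can choose a finite sum $K_0$ and shrink $\Omega$ so that $X(z)=K(z)^{-1}K_0-1$ has norm less than $1/2$.

Let $\Pi$ be the projection onto the modes $j\le0$, which is a contraction. The equation $R+\Pi(XR)=1$ has a solution $R(z)\in\Pi\mathcal B$, given by a Neumann series and holomorphic in $z$. Put $Y=(1+X)R$. Then $\Pi Y=1$ and $KY=K_0R$. ∎

It follows that $Y^t$ is defined for all $t\ge t_1$, while $W^t$ is defined for all $t\le t_2$. In particular $W(z)^0\in\mathcal M$ is defined and holomorphic in $z$.

Let $p$ be the spectral projection of $U$ for the arc $\{e(x):|x|\le\delta/2\}$, and put

$$
w=(e^5-1)(1-U)p .
$$

Then $\tau(p)=\delta$ and $\|w\|\le C\delta$. Since $\int_{\mathbb T}\log|1-e(x)|\,dx=0$, we have $\operatorname{ld}(1-U+w)=5\delta$.

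**Lemma 5.3.** *For all $z\in\Omega$,*

$$
\operatorname{ld}\big(S(z)+W(z)^0w\big)\ge\operatorname{Re}\Lambda(z)+\int\log a+5\delta .
$$

*Proof.* Fix $z$ and define

$$
f(t)=\operatorname{ld}(S^t+W^tw)-2\pi mt\qquad(|t|<t_2),
$$

$$
f_+(t)=\operatorname{ld}\big((\exp g_+)^t-U+Y^tw\big)\qquad(t>t_1).
$$

By Lemma 2.1(2), $f_+$ is nonincreasing and $f_+\ge\operatorname{ld}(1-U+w)=5\delta$. By (5.4), (D1) and Lemmas 5.1 and 5.2,

$$
f(t)=\operatorname{Re}\Lambda(z)+\int\log a+f_+(t),\qquad t_1<t<t_2 .
$$

Thus $f$ is finite and nonincreasing on $(t_1,t_2)$. By Lemma 2.1(1) it is convex on $(-t_2,t_2)$, so it is nonincreasing on that whole interval. Hence $f(0)\ge f(t)$ for $t\in(t_1,t_2)$, which proves the lemma. ∎

### 5.4. Monotonicity in the energy

Because $d$ depends on $z$, the derivative $S'(E_0)$ need not be positive. The extra term is a current. For real $f\in C(\mathbb T)$ put

$$
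J(f)=-i\,(faU-U^{-1}af).
$$

By a *state* we mean a positive linear functional on $\mathcal M$ of norm one, not necessarily normal.

**Proposition 5.4.** *Let $E\in\mathbb R$, let $\varrho$ be a state with $\varrho((H-E)^2)=0$, and put $\nu=\varrho(J(1))$. Then*

1. *$\varrho(J(f))=\nu\int f$ for all real $f\in C(\mathbb T)$;*
2. *$|\nu|\,L(E+i\eta)\le\eta$ for all $\eta>0$.*

The proof is in the appendix. We compare (2) with a lower bound on $L$. By (5.2), $\Lambda'(E_0)=i\kappa$ with $\kappa$ real.

**Lemma 5.5.** $\displaystyle\liminf_{\eta\downarrow0}L(E_0+i\eta)/\eta>|\kappa|$.

*Proof.* Choose $c_0>0$ so that, for small $\eta$, both $|\operatorname{Im}a|$ and $|\operatorname{Im}v|$ are at most $\eta/4$ on $|\operatorname{Im}\theta|\le c_0\eta$. Let $z=E_0+i\eta$. If $\operatorname{Im}r\le\eta/4$, then $\operatorname{Im}(z-v-r)\ge\eta/2$. So $a^2/(z-v-r)$ lies in the disc with centre $-ia^2/\eta$ and radius $|a|^2/\eta$, and

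$$
\operatorname{Im}\frac{a^2}{z-v-r}\le\frac{|a|^2-\operatorname{Re}a^2}{\eta}=\frac{2(\operatorname{Im}a)^2}{\eta}\le\frac\eta8 .
$$

The map (2.2) therefore sends the half-plane $\operatorname{Im}r\le\eta/4$ into a compact subset of its interior. So the cocycle is uniformly hyperbolic on this strip, with unstable direction in that half-plane.

The multiplier of this direction is $(z-v-r)/a$. Its numerator has positive imaginary part, so its winding number is zero. By (2.3), $L(z,t)=L(z)$ for $|t|\le c_0\eta$. By complex conjugation the same holds at $\bar z$, and $L(\bar z)=L(z)$.

By convexity, the affine function in (5.1) is a lower bound for $L(z,t)$ at all heights. Hence, for both signs,

$$
L(E_0+i\eta)=L(E_0\pm i\eta,c_0\eta)\ge2\pi mc_0\eta\mp\kappa\eta-O(\eta^2).
$$

The lower limit is thus at least $|\kappa|+2\pi mc_0$. ∎

The proof of the next statement is the compactness argument behind Finsler's lemma on quadratic forms.

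**Lemma 5.6.** *There is $n\ge1$ such that $S'(E_0)+nS(E_0)^2\ge1/n$.*

*Proof.* Write $\partial_z\psi(\theta,E_0)=i\varphi(\theta)$. Then $\varphi$ is real on $\mathbb T$ and has mean $\kappa$. The gauge transformation at $E_0$ maps $E_0-H$ to $S(E_0)$, and it maps $1+J(\varphi)$ to $S'(E_0)$. If the lemma fails, there are therefore states $\varrho_n$ with

$$
\varrho_n(1+J(\varphi))+n\varrho_n((H-E_0)^2)<1/n .
$$

A weak-$*$ cluster point $\varrho$ satisfies $\varrho((H-E_0)^2)=0$ and $\varrho(1+J(\varphi))\le0$. By Proposition 5.4(1), $1+\kappa\nu\le0$. But Proposition 5.4(2) and Lemma 5.5 give $|\kappa\nu|<1$, a contradiction. ∎

### 5.5. Conclusion

Take $n$ from Lemma 5.6 and put $V(z)=1+n(z-E_0)S(z)$. Shrink $\Omega$ so that $V(z)$ is invertible. Set

$$
T=VS,\qquad B=VW^0,\qquad h=\operatorname{ld}V+\operatorname{Re}\Lambda+\int\log a .
$$

For real $E$, the element $T(E)=S(E)+n(E-E_0)S(E)^2$ is self-adjoint. The rest of (a) follows from (5.2), (5.3) and (D1). Since $T'(E_0)=S'(E_0)+nS(E_0)^2$, property (b) is Lemma 5.6. Property (c) follows from Lemma 5.3 and (D1). ∎

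## 6. Proof of Lemma 3.4

For $0<s<1$ let

$$
X_s=\Big\{E:\ \limsup_{r\downarrow0}r^{-s}N([E-r,E+r])\ge1\Big\}.
$$

The Vitali covering lemma gives $\mathcal H^s(X_s)<\infty$. By (2.1),

$$
L(E+i\eta)-L(E)=\int_0^\infty N([E-r,E+r])\,\frac{\eta^2\,dr}{r(r^2+\eta^2)}. \tag{6.1}
$$

Put $C_s=1+\int_0^\infty u^{s-1}(1+u^2)^{-1}du$. If $L(E)=0$ and $E\notin X_s$, then (6.1) gives

$$
L(E+i\eta)\le C_s\eta^s\quad\text{for all sufficiently small }\eta>0. \tag{6.2}
$$

Now take $s=1/(1+k)$. Let $Z_n$ be the set of zeros of $L$ in $I$ that have distance greater than $1/n$ from $\partial I$ and satisfy (6.2) for all $\eta\le1/n$. These sets increase, and they cover the zeros of $L$ in $I\setminus X_s$.

Let $E\in Z_n$ and $\eta\le1/n$. By (2.1), $L(E+i\eta)$ is the Poisson integral of the nonnegative function $L|_{\mathbb R}$. Hence

$$
\int_{E-\eta}^{E+\eta}L\le2\pi\eta\,L(E+i\eta)\le2\pi C_s\eta^{1+s}.
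$$

So $L\le2\pi C_s\eta^s$ on a subset of $(E-\eta,E+\eta)$ of measure at least $\eta$. By (3.1), a $2\eta$-separated subset of $Z_n$ has at most $C\eta^{sk-1}=C\eta^{-s}$ points, with $C$ independent of $n$.

A maximal such subset yields a cover of $Z_n$ by at most $C\eta^{-s}$ intervals of length $4\eta$. Letting $\eta\to0$ gives $\mathcal H^s(Z_n)\le4^sC$. Letting $n\to\infty$ completes the proof. ∎

## 7. Spectral analysis

### 7.1. Singular Jacobi matrices: proof of Theorem 3

We check Definition 3.1 at an arbitrary $E_0\in\mathbb R$, with $T(z)=z-H$, $B=-U^{-1}$ and $h=\int\log a$. Properties (a) and (b) are immediate.

Let $p$ be the indicator function of $\{|\theta-\theta_0|\le\delta/2\}$, and let $w=(e^5-1)ap$. Then $\|w\|\le C\delta^k$. Following Herman [H], consider the subharmonic function

$$
\zeta\mapsto\operatorname{ld}\big(\zeta(z-v)-\zeta^2aU-U^{-1}(a+w)\big).
$$

By the gauge transformation $U\mapsto\zeta U$, it equals $\operatorname{ld}(T(z)+Bw)$ on the unit circle. At $\zeta=0$ it equals $\int\log(a+w)=h+5\delta$. This proves (c).

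The set $\{L\le1\}$ is bounded, so finitely many intervals from Lemma 3.2 cover it. This gives (1). Lemma 3.4 gives (2). ∎

### 7.2. Critical energies: proof of Theorem 2 and of Theorem 1(1), (2)

Each $\mathcal C_m$ has countably many isolated points, and $\mathcal C=\bigcup_{m\ge1}\mathcal C_m$. At all other points of $\mathcal C$, Lemmas 3.3 and 3.2 apply with $k=1$. This proves Theorem 2.

Countably many of the resulting intervals cover $\mathcal C$ up to a countable set. Lemma 3.4 then gives Theorem 1(1).

By (G1), $L$ is continuous and $\omega$ is upper semicontinuous and integer valued. So $\mathcal C$ is compact. If $\mathcal C=\mathcal C_m$, then every point of $\mathcal C$, isolated or not, has a neighbourhood in which $\mathcal C$ has finite $\mathcal H^{1/2}$ measure. Compactness gives Theorem 1(2). ∎

### 7.3. Liouville frequencies: proof of Theorem 1(3)

As in [LS, ALSZ], we compare with periodic operators at slightly complex energies. Theorem 2 replaces the explicit information about Harper's operator used there.

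Let $I$ be a bounded interval as in Theorem 2, and fix $s\in(0,1)$. Since $\dim_HX_s\le s$ and $s$ is arbitrary, it suffices to prove that

$$
Z=\{E\in I\setminus X_s:\ L(E)=0\}
$$

has dimension at most $s$.

There are $b>0$ and rationals $p/q$, with $q\to\infty$, such that $|\alpha-p/q|\le e^{-bq}$. Put $\eta=e^{-bq/4}$ and $y=\eta^{s/4}$. Let $N_q$ and $L_q$ be the $\theta$-averaged density of states and Lyapunov exponent at frequency $p/q$. They satisfy (2.1). If $\Delta_q(E,\theta)$ is the trace of the transfer matrix over one period, then

$$
L_q(E)=\frac1q\int_{\mathbb T}\operatorname{arccosh}\max\big(1,\tfrac12|\Delta_q(E,\theta)|\big)\,d\theta. \tag{7.1}
$$

**Comparison of the exponents.** Cutting either operator into blocks of length $n$ costs $O(1/n)$ in trace norm per site. The blocks for the two frequencies with the same initial phase differ by $O(n|\alpha-p/q|)$ in norm. Take $n\approx\eta^{-2}$ and average over the phase. Lidskii's inequality then gives

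$$
\Big|\int f\,dN-\int f\,dN_q\Big|\le C\eta^2\operatorname{Lip}(f)
$$

for Lipschitz $f$. In particular,

$$
|L(E+i\eta)-L_q(E+i\eta)|\le C\eta,\qquad E\in\mathbb R. \tag{7.2}
$$

By (2.1), the function $L(\cdot+i\eta)-L$ is nonnegative and has integral $\pi\eta$ over $\mathbb R$. The same holds for $L_q$. Therefore

$$
\int_I|L-L_q|\le C\eta. \tag{7.3}
$$

**A bound on the discriminant.** Let $E\in Z$. By (6.2) and (7.2), $L_q(E)\le L_q(E+i\eta)\le C\eta^s$ for large $q$.

Since $L(E)=0$, unique ergodicity gives, for each $\sigma>0$, a length $n$ at which all transfer matrices have norm less than $e^{\sigma n}$. This bound persists at nearby frequencies. By submultiplicativity and the product rule, $|\partial_\theta\Delta_q(E,\cdot)|\le e^{o(q)}\le1/y$ for large $q$.

If $|\Delta_q(E,\cdot)|$ exceeded $2+2y$ somewhere, it would exceed $2+y$ on an interval of length $y^2$. Then (7.1) would give $L_q(E)\ge y^{5/2}/(Cq)$, contradicting $L_q(E)\le Cy^4$. Hence

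$$
\max_\theta|\Delta_q(E,\theta)|\le2+2y\quad\text{for all large }q. \tag{7.4}
$$

**The covers.** For $E\in I$, the function $\Delta_q(E,\cdot)$ is bounded by $e^{Cq}$ on a fixed strip. So it has a Fourier truncation $\widetilde\Delta_q$ of degree $O(q)$ with error at most $y$ on $I\times\mathbb T$. Put

$$
Z_q=\{E\in I:\ |\widetilde\Delta_q(E,\theta)|\le2+3y\ \text{ for all }\theta\}.
$$

By (7.4), each point of $Z$ lies in $Z_q$ for all large $q$.

The function $\widetilde\Delta_q$ is a polynomial of degree $O(q)$ in $(E,\cos2\pi\theta,\sin2\pi\theta)$. Thus $I\setminus Z_q$ is the projection of a subset of $\mathbb R^3$ defined by a bounded number of polynomial conditions of degree $O(q)$. Such a set has at most $q^C$ connected components [BPR]. So $Z_q$ is a union of at most $q^C+1$ intervals.

On $Z_q$ we have $L_q\le2\sqrt y$, by (7.1). Theorem 2 and (7.3) now give

$$
|Z_q|\le|\{E\in I:L(E)\le3\sqrt y\}|+C\eta/\sqrt y\le C\sqrt y .
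$$

This is exponentially small in $q$. The $s$-th powers of the lengths of the intervals of all the sets $Z_q$ therefore have a finite sum. Hence $\mathcal H^s(Z)=0$. ∎

### 7.4. Non-critical energies: proof of Theorem 4

We quote three results on Schrödinger operators with a given analytic potential. They hold for almost every $\alpha$, and they are used nowhere else in this paper.

- Every subcritical energy has a neighbourhood on which the spectral measures of $H_\theta$ are absolutely continuous for almost every $\theta$ [A2, AJ].
- Every neighbourhood of a supercritical energy meets $\Sigma$ in a set of positive measure [GS, DGSV].
- For almost every $\theta$, the restrictions of the spectral measures to $\{L>0\}$ are carried by a set of zero capacity, and hence of Hausdorff dimension zero [S].

If $|\Sigma\cap I|=0$, the first two results show that $\Sigma\cap I\subset\mathcal C$. By the first and third, the singular parts of the spectral measures are carried by the union of $\mathcal C$ and a set of dimension zero. Both claims now follow from Theorem 1(1). ∎

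## Appendix A. Proof of Proposition 5.4

By the Cauchy–Schwarz inequality,

$$
\varrho(x(H-E))=\varrho((H-E)x)=0\qquad\text{for all }x\in\mathcal M. \tag{A.1}
$$

For real continuous $f$ we have $[H,f]=iJ(f(\cdot+\alpha)-f)$. So the signed measure $f\mapsto\varrho(J(f))$ is invariant under rotation by $\alpha$. It is therefore a multiple of Lebesgue measure, which proves (1).

For (2) we may assume $\nu\ne0$. We show that the state provides a measurable invariant norm for the cocycle. The resulting estimate is of the kind familiar from Kotani theory; compare [DS].

Put $x_1=1$ and $x_2=U^{-1}a$. Define a positive semidefinite $2\times2$ matrix measure $Q$ on $\mathbb T$ by

$$
\int f\,dQ_{jl}=\varrho(x_j^*fx_l),\qquad f\in C(\mathbb T).
$$

With $A=A_E$ we have

$$
Ux_1=A_{11}x_1+A_{12}x_2+a^{-1}(H-E),\qquad Ux_2=A_{21}x_1+A_{22}x_2 .
$$

Together with (A.1), this gives

$$
\int f(\theta-\alpha)\,dQ=\int f\,A\,dQ\,A^{\mathsf T}.
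$$

Let $G(\theta)$ be the entrywise real part of the density of the absolutely continuous part of $Q$. Then

$$
G(\theta+\alpha)=A(\theta)G(\theta)A(\theta)^{\mathsf T}\quad\text{a.e.},\qquad\int G_{11}\le\varrho(1)=1 .
$$

By (1), $\operatorname{Im}Q_{21}$ is $\nu/2$ times Lebesgue measure. Positivity of $Q$ then gives $\det G\ge\nu^2/4$, so $G$ is positive definite almost everywhere.

Define norms on $\mathbb C^2$ by $\|\xi\|_\theta^2=\langle G(\theta)^{-1}\xi,\xi\rangle$. Then $A(\theta)$ is an isometry from $\|\cdot\|_\theta$ to $\|\cdot\|_{\theta+\alpha}$. Moreover,

$$
A_{E+i\eta}=A\,(1+i\eta M),\qquad M=\begin{pmatrix}0&0\\-1&0\end{pmatrix},\qquad\|M\|_\theta=\frac{G_{11}}{\sqrt{\det G}}\le\frac{2G_{11}}{|\nu|}.
$$

A nilpotent operator $X$ on a two-dimensional Hilbert space satisfies

$$
\|1+X\|=\tfrac12\|X\|+\sqrt{1+\tfrac14\|X\|^2}\le e^{\|X\|/2}.
$$

Hence the $n$-step transfer matrix at $E+i\eta$, as a map from $\|\cdot\|_\theta$ to $\|\cdot\|_{\theta+n\alpha}$, has norm at most

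$$
\exp\Big(\frac\eta{|\nu|}\sum_{j=0}^{n-1}G_{11}(\theta+j\alpha)\Big).
$$

Almost every orbit returns infinitely often to a set on which $G$ and $G^{-1}$ are bounded. Along these returns, the ergodic theorems of Birkhoff and Kingman give

$$
L(E+i\eta)\le\frac{\eta}{|\nu|}\int G_{11}\le\frac{\eta}{|\nu|}.\qquad∎
$$
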